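\documentclass[a4paper,11pt,leqno]{article}
\usepackage{amsmath,amssymb,amsthm}
\usepackage[mathscr]{eucal}

\newcounter{segno}[section]
\renewcommand{\thesegno}{\thesection.\arabic{segno}}
\newenvironment{segment}{\par\medskip\refstepcounter{segno}\noindent\textbf{(\thesegno)\ }}{\par\medskip}
\newenvironment{segproc}[1]{\textbf{#1.\ }\em}{\par}
\newenvironment{proclamation}[1]{\par\medskip\noindent\textbf{#1.\ }\em}{\par\medskip}
\numberwithin{equation}{segno}

\newcommand{\CC}{\mathbb{C}}
\newcommand{\FF}{\mathbb{F}}
\newcommand{\GG}{\mathbb{G}}
\newcommand{\NN}{\mathbb{N}}
\newcommand{\PP}{\mathbb{P}}
\newcommand{\QQ}{\mathbb{Q}}
\newcommand{\ZZ}{\mathbb{Z}}
\newcommand{\Bscr}{{\mathscr B}}
\newcommand{\Escr}{{\mathscr E}}
\newcommand{\Mscr}{{\mathscr M}}
\newcommand{\Oscr}{{\mathscr O}}
\newcommand{\Qscr}{{\mathscr Q}}
\newcommand{\Sscr}{{\mathscr S}}
\newcommand{\pfr}{{\mathfrak p}}
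\newcommand{\mfr}{{\mathfrak m}}
\newcommand{\Gbar}{\bar{G}}
\newcommand{\Kbar}{\bar{K}}
\DeclareMathOperator{\codim}{codim}
\DeclareMathOperator{\DR}{DR}
\DeclareMathOperator{\gr}{gr}
\DeclareMathOperator{\Hom}{Hom}
\DeclareMathOperator{\Lie}{Lie}

\begin{document}

\title{A Schneider--Lang theorem for the mod $p$ period morphism}
\author{Claude}
\date{Autonomous unpublished manuscript}
\maketitle

\noindent{\scshape Abstract.}
The $F$-zips of the reductions of a $g$-dimensional abelian variety over a number field give a $2g\times g$ matrix modulo almost every prime of degree one. We prove that a block obtained by keeping $d$ columns and deleting $n<d$ rows takes a prescribed value at only $O(X^{g/(g+d-n)})$ primes of norm at most $X$. This holds unconditionally, for every abelian variety and every choice of bases, and it is false for $n=d$. It implies a transcendence theorem for mod $p$ periods.

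\bigskip

\section*{Introduction}

The mod $p$ period morphism $\zeta$ of \cite{We} sends a principally polarized abelian variety in characteristic $p$, with a symplectic basis of its de Rham cohomology, to its $F$-zip \cite{MW}. It is faithfully flat \cite{We}, and even smooth \cite{Zh}. These results describe how the periods vary when $p$ is fixed and the abelian variety moves. In this paper the abelian variety is fixed and $p$ moves.

Let $A$ be an abelian variety of dimension $g$ over a number field $K$. Put $H=H^1_{\DR}(A/K)$ and $C=H^0(A,\Omega^1_A)\subset H$. Let $\pfr$ be a prime of good reduction with residue field $\FF_p$. The Frobenius endomorphism of the reduction of $A$ induces an injective linear map
\[
\varphi_\pfr\colon (H/C)\bmod\pfr\ \longrightarrow\ H\bmod\pfr .
\]
This is the map $\varphi_0$ of the $F$-zip. Its image is the conjugate filtration, and its composition with $H\to H/C$ is the Hasse--Witt operator. If $A$ is principally polarized and a symplectic basis of $H$ is fixed, then $\varphi_\pfr$ carries the same information as the value of $\zeta$ at the reduction of $A$.

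One expects the maps $\varphi_\pfr$ to satisfy no algebraic relations over $K$ except those that come from geometry. Rosen \cite{Ro} has formulated period conjectures of this kind. Serre's conjecture that $A$ has infinitely many ordinary primes is a related instance: it excludes the relation that the Hasse--Witt determinant vanishes. For complex periods, the first general results towards the period conjecture were those of Schneider and Lang \cite{La}, by which a large enough block of the matrix of periods and quasi-periods cannot be algebraic. We prove a quantitative analogue modulo $p$.

\begin{proclamation}{Theorem}
Let $U\subset H/C$ and $N\subset H$ be $K$-subspaces of dimensions $d>n$, and let $\phi\colon U\to H/N$ be a $K$-linear map. The number of primes $\pfr$ of degree one and of norm at most $X$ for which the map $U\to H/N$ induced by $\varphi_\pfr$ is the reduction of $\phi$ is
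\[
O\bigl(X^{g/(g+d-n)}\bigr).
\]
\end{proclamation}

The bound is uniform in $\phi$ as long as the logarithmic height of $\phi$ is $O(\log X)$; see \eqref{main}. The case $d=1$, $n=0$ says that for a single class $v\neq0$ in $H^1(A,\Oscr_A)$, the class $\varphi_\pfr(v)$ takes a given value for only $O(X^{g/(g+1)})$ primes. The inequality $d>n$ cannot be weakened. For $d=g$ and $n=0$ the uniform bound is optimal up to a factor $\log X$ \eqref{sharp}.

Call a sequence $(a_p)$ with $a_p\in\FF_p$ \emph{algebraic} if some nonzero $f\in\ZZ[t]$ satisfies $f(a_p)=0$ for almost all $p$, and \emph{transcendental} otherwise.

\begin{proclamation}{Corollary}
Let $A$ be an abelian variety over $\QQ$, and choose any bases of $H/C$ and $H$. Then the $2g\times g$ matrix of sequences $(\varphi_p)_p$ has $g$ transcendental entries, no two of which lie in the same row or column.
\end{proclamation}

The earlier transcendence results for these sequences that we know of concern the trace of Frobenius. They are due to Luca and Zudilin \cite{LZ}, Matsusaka and Seki \cite{MS}, and Tsuruta \cite{Ts}. They use that the trace is the reduction of a small integer which is visible in the $\ell$-adic representations. A general block of $\varphi_\pfr$ has neither property. For primes with a prescribed trace, the Chebotarev method saves a power of $\log X$, and it saves a power of $X$ under the generalized Riemann hypothesis (\cite{Se}, \cite{TZ}, \cite{CDSS}). Elkies \cite{El} obtained an unconditional power saving for the supersingular primes of an elliptic curve. The algebraicity theorems of Bost \cite{Bo} do apply to conditions on the matrix itself, but they assume them at almost all primes.

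Our theorem falls short of the full expectation above. It does not treat non-linear relations such as the one in Serre's conjecture. Nor does it reach the boundary case $d=n$, which contains the Lang--Trotter problem for elliptic curves.

The proof uses an interpolation determinant on a vector extension of $A\times A$. We take sections of degree $X$ on the first factor, of degree one on the second, and of degree at least $X$ along the fibres. In characteristic $p\le X$ the graph of Frobenius lifts to this extension. The sections restrict to a small space on the graph and on a thick neighbourhood of it. If the block of $\varphi_\pfr$ has the prescribed value, the graph is tangent to a subspace of the Lie algebra which does not depend on $\pfr$. The determinant of the jets along this subspace is then divisible by a very high power of $\pfr$. Interpolation determinants are due to Laurent \cite{Lt}, and our $p$-adic estimate is in the spirit of Heath-Brown \cite{HB} and Salberger \cite{Sa}. The use of the tangent direction of the graph of Frobenius goes back to Stepanov and Bombieri \cite{Bm}. The zero estimate is Philippon's (\cite{Ph1}, \cite{Ph2}). Derivatives of theta functions on the universal vector extension also occur in \cite{Mo}.

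Section 1 collects facts about vector extensions. In Section 2 we attach a group and a space of sections to a block. Section 3 contains the zero estimate, which makes the determinant nonzero. Section 4 treats the graph of Frobenius and proves the theorem and its corollaries.

\smallskip

\noindent{\itshape Notation}. We fix embeddings $K\subset\Kbar\subset\CC$. For a multi-index $\gamma$ we write $|\gamma|$ for the sum of its entries. The identity component of an algebraic group $B$ is $B^0$.


\section{Preliminaries on vector extensions}

\begin{segment}\label{UVE}
Let $A$ be an abelian scheme over a ring, let $H$ be its first de Rham cohomology, and let $C\subset H$ be the Hodge filtration. The universal vector extension $E(A)$ is an extension of $A$ by the vector group dual to $H/C$. We use the following facts (\cite{MM}, Chapter~I, together with the duality of \cite{BBM}~5.1).

The formation of $E(A)$ is functorial and commutes with base change. For a homomorphism $f$ of abelian schemes, $E(f)$ is linear on the vector parts. The module of invariant differentials of $E(A)$ is functorially identified with $H$, and $C$ corresponds to the differentials that come from $A$. Over a field of characteristic zero every homomorphism $E(A)\to\GG_a$ is zero.

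If $P\subset H$ is a direct summand containing $C$, we let $E_P$ be the quotient of $E(A)$ by the vector subgroup annihilated by $P$. Its module of invariant differentials is $P$.
\end{segment}

\begin{segment}\label{semistable}
Let $A$ be an abelian variety of dimension $g$ over $K$. Every abelian subvariety $B\subset A_\CC$ is defined over $\Kbar$. We denote by $H_B$ the kernel of the restriction map from $H$ to $H^1_{\DR}(B)$, and we omit extensions of scalars from the notation. The space $C\cap H_B$ has dimension $\codim B$. De Rham cohomology is exact on abelian varieties up to isogeny, so
\[
H_{B+B'}=H_B\cap H_{B'},\qquad H_{(B\cap B')^0}=H_B+H_{B'} .
\]

\begin{proclamation}{Lemma}
Assume that $A$ is simple over $K$, and let $Q\subset H$ be a $K$-subspace. Then every abelian subvariety $B\subset A_\CC$ satisfies
\[
\dim(Q\cap H_B)\le \frac{\codim B}{g}\,\dim Q .
\]
If equality holds and $B\ne A$, the Galois conjugates of $Q\cap H_B$ span $Q$.
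\end{proclamation}

\begin{proof}
Let $f(B)$ be the left side minus the right side. Then
\[
f(B+B')+f((B\cap B')^0)\ge f(B)+f(B'),
\]
with equality if and only if $Q\cap(H_B+H_{B'})=(Q\cap H_B)+(Q\cap H_{B'})$. The function $f$ takes finitely many values. If it is maximal at $B$ and at $B'$, then equality holds and $f$ is maximal at $(B\cap B')^0$.

Suppose that $f$ is maximal at some $B\neq A$. The identity component of the intersection of the conjugates of $B$ is defined over $K$, hence is zero. So the maximum is $f(0)=0$, and the conjugates of $Q\cap H_B$ span $Q\cap H_0=Q$. Since $f(A)=f(0)=0$, this proves both assertions.
\end{proof}
\end{segment}

\begin{segment}\label{sections}
Let $q\colon G\to Y$ be an extension of an abelian scheme $Y$ by $\GG_a^e$. Locally on $Y$ the algebra $\Bscr=q_*\Oscr_G$ is a polynomial ring in fibre coordinates $u_1,\dots,u_e$, which are unique up to the addition of functions on $Y$. Therefore the subsheaves $\Bscr_t$ of polynomials of degree at most $t$ are well defined, and canonically
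\[
\gr\Bscr=\Oscr_Y[\bar u_1,\dots,\bar u_e].
\]
In particular $\Bscr_t$ is an iterated extension of $\binom{t+e}{e}$ copies of $\Oscr_Y$.

Now let the base be a field of characteristic zero, and let $M$ be a very ample line bundle on $Y$. Since $H^1(Y,M)=0$, the bundle $\Bscr_t\otimes M$ is globally generated and has $\binom{t+e}{e}h^0(M)$ independent sections.

The projective bundle $\Gbar=\PP(\Bscr_1)$ is a smooth compactification of $G$. Translations extend to it and preserve the divisor $Z_\infty=\Gbar\setminus G$. The line bundle $L=q^*M(tZ_\infty)$ on $\Gbar$ is globally generated, and $H^0(\Gbar,L)=H^0(Y,\Bscr_t\otimes M)$. Letting $t$ grow, we see that $Z_\infty$ is nef. Counting sections of the powers of $L$ gives, with $\nu=\dim G$,
\begin{equation}\label{volume}
L^\nu=\nu!\,h^0(M)\,t^e/e! .
\end{equation}
\end{segment}

\begin{segment}\label{nabla}
\begin{segproc}{Lemma}
Over a field of characteristic zero there are differential operators $\nabla_1,\dots,\nabla_e$ of order at most one on $q^*M$ such that $\nabla_i$ maps $\Bscr_t\otimes M$ into $\Bscr_{t+1}\otimes M$ and induces multiplication by $\bar u_i$ on $\gr\Bscr\otimes M$.
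\end{segproc}

\begin{proof}
Take a covering $(Y_a)$ of $Y$ on which $M$ and the torsor $G$ are trivial. A section of $q^*M$ is a family of functions with $f_a=g_{ab}f_b$. The map $\partial\mapsto(\partial g_{ab}/g_{ab})$ from $\Lie Y$ to $H^1(Y,\Oscr_Y)$ is bijective, because up to sign it is the differential of the isogeny $Y\to Y^\vee$ defined by $M$. So we can choose $\partial_i\in\Lie Y$ and fibre coordinates $u_{i,a}$ over $Y_a$ such that
\[
u_{i,b}-u_{i,a}=\partial_ig_{ab}/g_{ab}.
\]
Lift $\partial_i$ to an invariant vector field on $G$. The operators $\partial_i+u_{i,a}$ then glue to an operator $\nabla_i$. As $\partial_i$ commutes with translations in the fibres, $\partial_i(u_{j,a})$ is a function on $Y_a$. Hence $\partial_i$ preserves $\Bscr_t$, and the assertion follows.
\end{proof}
\end{segment}


\section{The group attached to a block}

\begin{segment}\label{setup}
Let $A$, $U$, $N$, $d$, $n$ be as in the theorem, so that $n<d\le g$. Let $P\subset H$ be the inverse image of $U$. It has dimension $g+d$. We choose a complement $N'$ of $N$ in $H$, and we view $\phi$ as a linear map
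\[
\phi\colon P\to N'\quad\text{with}\quad\phi(C)=0 .
\]
Fix bases of $C$, $N$ and $N'$, and extend the basis of $C$ to a basis of $P$. The \emph{size} $\|\phi\|$ is the least real number $b\ge1$ with the following property: for some positive integer $b_0\le b$, the matrix entries of $b_0\phi$ are algebraic integers whose conjugates have absolute value at most $b$.

Let $R$ be obtained from the ring of integers of $K$ by inverting a nonzero integer divisible by the discriminant. We choose it so that $A$ extends to an abelian scheme over $R$, our bases span direct summands of its de Rham cohomology, and $H=N\oplus N'$ over $R$. We keep the same letters for these models. We will invert finitely many further primes when convenient, always independently of $\phi$ and $X$.

Let $\Sigma(\phi,X)$ be the set of primes $\pfr$ of $R$ with residue field $\FF_p$, $p\le X$, such that $\phi$ is integral at $\pfr$ and
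\begin{equation}\label{condition}
\pi^*\eta-\phi(\eta)\in N/\pfr N\qquad\text{for all }\eta\in P/\pfr P .
\end{equation}
Here $\pi$ is the Frobenius endomorphism of $A\otimes R/\pfr$. It kills $C$ and induces $\varphi_\pfr$. Since $\varphi_\pfr$ is injective and $d>n$, the set $\Sigma(0,X)$ is empty.

All constants below, including those implied by $O$, $\ll$ and $\asymp$, are independent of $\phi$ and $X$. So is the meaning of ``$X$ is large''.
\end{segment}

\begin{segment}\label{reduction}
To bound $\#\Sigma(\phi,X)$ we may assume that $A$ is simple over $K$. Indeed, an exact sequence $0\to A_2\to A\to A_1\to0$ of nonzero abelian varieties over $K$ gives an exact sequence $0\to H_1\to H\to H_2\to0$. It is strictly compatible with the Hodge filtrations and, modulo $\pfr$, compatible with $\pi^*$. Let $U_1,N_1$ be the intersections of $U,N$ with the first term, and let $U_2,N_2$ be their images in the last term. The integers $g$, $d$, $n$ are additive. So for $i=1$ or $i=2$ we have
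\[
(d_i-n_i)/g_i\ge(d-n)/g ,
\]
and the exponent in the theorem for $(A_i,U_i,N_i)$ is at most the one for $(A,U,N)$.

Fix a linear retraction $H/N\to H_1/N_1$ and a linear section $U_2\to U$. Composing $\phi$ with these and with the natural maps gives $\phi_i\colon U_i\to H_i/N_i$ with $\|\phi_i\|\ll\|\phi\|$. After inverting finitely many primes we have $\Sigma(\phi,X)\subset\Sigma(\phi_i,X)$. The reduction follows by induction on $g$.

From here until the proof of \eqref{main} is complete, we assume that \emph{$A$ is simple over $K$ and $\phi\ne0$}.
\end{segment}

\begin{segment}\label{group}
Put
\[
Y=A\times A,\qquad G=E(A)\times E_P,\qquad \nu=\dim G=3g+d .
\]
The group $G$ is an extension of $Y$ by a vector group $V$ of dimension $g+d$, and it does not depend on $\phi$. Its space of invariant differentials is $H\oplus P$. It contains the subspace
\[
\Xi=\{(\xi,\eta)\in H\oplus P\mid \xi+\phi(\eta)\in N\}.
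\]
A basis of $\Xi$ consists of the $(\xi,0)$, with $\xi$ in the basis of $N$, and the $(-\phi(\eta),\eta)$, with $\eta$ in the basis of $P$. We complete it to a basis of $H\oplus P$ by the $(\xi,0)$ with $\xi$ in the basis of $N'$. This is an integral basis at every prime of $R$ where $\phi$ is integral.

Invariant differentials on $G$ are closed, so over $K$ they have formal primitives vanishing at the origin. Let $y=(y_j)$ be the primitives of the basis of $\Xi$, and let $x=(x_i)$ be those of the remaining basis vectors. Then $(x,y)$ is a system of formal coordinates on $G_K$. The partial derivatives $\partial_1,\dots,\partial_\nu$ in these coordinates are invariant vector fields. They are linear combinations of fixed vector fields, with coefficients that are constants or entries of $\phi$.
\end{segment}

\begin{segment}\label{parameters}
Let $X$ be a large integer. Define $\varepsilon>0$ by $\varepsilon^{-(g+d)}=2^{g+2}(g+d)!$, and put
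\[
T=\bigl\lceil X^{(g+d)/(g+d-n)}\bigr\rceil,\qquad W=T^{g/(g+d)},\qquad m=\lfloor\varepsilon T/W\rfloor .
\]
Then $W\asymp X^{g/(g+d-n)}$ and $m\asymp T/W$. Moreover
\begin{equation}\label{numerics}
T=W^{(g+d)/g},\qquad T/X\ge W^{n/g},\qquad m^{g+d}\le\varepsilon^{g+d}T^d .
\end{equation}

Fix a very ample line bundle $L_0$ on $A$ whose ring of sections is generated in degree one, and put $\chi=h^0(L_0)$. Fix a section $\theta_0$ of $L_0$ which does not vanish at the origin. We may assume that $L_0$ is ample over $R$ and that $\theta_0$ generates it along the zero section. Put
\[
M=L_0^{\otimes X}\boxtimes L_0,\qquad \Sscr=H^0(Y_K,\Bscr_T\otimes M).
\]
By \eqref{sections} the dimension $\rho$ of $\Sscr$ satisfies
\begin{equation}\label{rho}
\rho=\chi^2X^g\binom{T+g+d}{g+d}\ \ge\ \frac{\chi^2X^g(T+1)^{g+d}}{(g+d)!}.
\end{equation}
Dividing by $\theta_0^X\boxtimes\theta_0$, we regard the elements of $\Sscr$ as functions near the origin of $G$, and hence as power series in $(x,y)$.
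\end{segment}

\begin{segment}\label{size}
\begin{segproc}{Lemma}
The space $\Sscr$ has a basis $F_1,\dots,F_\rho$ of sections defined over $R$ with the following property. For every fixed $\kappa\ge1$, the numbers $\partial^\gamma F_i(0)$ with $|\gamma|\le\kappa T$ have a common denominator in $\ZZ$ such that this denominator and all conjugates of these numbers have absolute value at most $\exp O\bigl(T\log(X\|\phi\|)\bigr)$.
\end{segproc}

\begin{proof}
Apply \eqref{nabla} to $M_0=L_0\boxtimes L_0$. Fix bases of $H^0(L_0)$ and $H^0(M_0)$. We may assume that these bases and the operators $\nabla_i$ are defined over $R$. Consider the sections
\[
\Theta\cdot\nabla_1^{k_1}\cdots\nabla_{g+d}^{k_{g+d}}\theta,\qquad |k|\le T .
\]
Here $\theta$ lies in the basis of $H^0(M_0)$, and $\Theta$ is a monomial of degree $X-1$ in the basis of $H^0(L_0)$, pulled back from the first factor. Such a section has leading form $\Theta\theta\bar u^k$. The products $\Theta\theta$ span $H^0(M)$, so these sections span $\Sscr$. We choose the $F_i$ among them.

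The coordinate ring of the affine open set $\theta_0\boxtimes\theta_0\ne0$ in $G_K$ has finitely many generators. The fixed sections become polynomials in them. The $\nabla_i$ and the fixed vector fields of \eqref{group} become operators of order at most one with polynomial coefficients. So $\partial^\gamma F_i$ arises from a fixed polynomial by $O(T)$ steps, each of which is a multiplication by a fixed polynomial or an application of some $\nabla_j$ or $\partial_j$. Each step raises the degree by $O(1)$, multiplies a common denominator of the coefficients by $O(\|\phi\|)$, and multiplies the sum of their absolute values, in any complex embedding, by $O(T\|\phi\|)$. Now evaluate at the origin, and note that $\log T\ll\log X$.
\end{proof}
\end{segment}


\section{A zero estimate}

\begin{segment}\label{philippon}
In this section we work over $\CC$. Let $L=q^*M(TZ_\infty)$, so that $H^0(\Gbar,L)=\Sscr\otimes_K\CC$. For a closed subvariety $G'\subset G$ we denote by $\deg G'$ the degree of its closure with respect to $L$. Let $T_1,\dots,T_\nu$ be positive real numbers, and put $\|\gamma\|=\sum\gamma_i/T_i$.

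The next lemma is a form of Philippon's zero estimate (\cite{Ph1}, \cite{Ph2}). We include the proof because we need a constant that is independent of $L$.

\begin{proclamation}{Lemma}
Let $F\ne0$ be a section of $L$ with $\partial^\gamma F(0)=0$ for $\|\gamma\|\le\nu$. Then there is a connected algebraic subgroup $G'\subset G$ of codimension $c>0$ such that
\[
\deg G'\cdot\prod_{i\in\Phi}T_i\ \le\ 2^c\,c!\,L^\nu
\]
for every set $\Phi$ of $c$ indices for which $(\partial_i)_{i\in\Phi}$ spans a complement of $\Lie G'$.
\end{proclamation}

\begin{proof}
For $0\le k\le\nu$ let $I_k\subset\Oscr_G$ be the ideal generated by the $\partial^\gamma f$ with $\|\gamma\|\le k$, where $f$ represents $F$ in a local trivialization. By the Leibniz rule it does not depend on the trivialization. The zero sets $Z_0\supset\dots\supset Z_\nu$ of these ideals contain $0$ and have dimension less than $\nu$. So for some $k<\nu$ there is an irreducible closed set $Z\subset Z_{k+1}$ with $\dim Z=\dim Z_k$. Let $G'$ be the identity component of the stabilizer of $Z$. Then $G'\ne G$. Writing $\tau_a$ for translation by $a$, put
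\[
I=\sum_{z\in Z}\tau_z^*I_k .
\]
The zero set of $I$ consists of those $a$ with $a+Z\subset Z_k$. For such $a$, the set $a+Z$ is one of the finitely many components of $Z_k$. So this zero set is a finite union of cosets of $G'$, and $G'$ is one of its components. Let $\ell$ be the length of $\Oscr_G/I$ at the generic point of $G'$.

We first bound $\ell$ from below. If $h$ is a local section of $I$ and $\|\gamma\|\le1$, then $\partial^\gamma h$ vanishes on $G'$, because $Z+G'\subset Z_{k+1}$. At the generic point of $G'$ choose equations $(t_i)_{i\in\Phi}$ of $G'$ such that $\partial_it_j=\delta_{ij}$ on $G'$. Let $\gamma\in\NN^\Phi$ with $\|\gamma\|\le1$. The map $h\mapsto(\partial^\gamma h)|_{G'}$ does not kill $t^\gamma$. It does kill the ideal generated by $I$ and by the monomials $t^{\gamma'}\ne t^\gamma$ with $|\gamma'|\ge|\gamma|$. Adjoining these $t^\gamma$ to $I$ in order of decreasing degree therefore gives a strictly increasing chain of ideals. Hence
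\[
\ell\ \ge\ \#\{\gamma\in\NN^\Phi\mid\|\gamma\|\le1\}\ \ge\ \frac1{c!}\prod_{i\in\Phi}T_i .
\]

Next we show that $I\otimes L^{\otimes2}$ is generated on $G$ by sections that extend to $\Gbar$. By the theorem of the square on $Y$ and the invariance of $Z_\infty$, there are isomorphisms $\tau_a^*L\otimes\tau_{-a}^*L\cong L^{\otimes2}$. Near a given $z\in Z$ they can be chosen holomorphically in $a$. For a section $F'$ of $L$, expand $\tau_a^*F\otimes\tau_{-a}^*F'$ in the coordinates $(x,y)$ of $a-z$. The coefficients with $\|\gamma\|\le k$ are global sections of $L^{\otimes2}$, and they lie in $\tau_z^*I_k$. By the Leibniz rule they generate $\tau_z^*I_k$ at every point where $\tau_{-z}^*F'$ does not vanish. Since $L$ is globally generated, this proves the claim.

We may now choose $c$ such sections of $I\otimes L^{\otimes2}$ which form a regular sequence at the generic point of $G'$. Intersect their divisors one at a time, and discard at each step the components that do not contain $G'$. As $L$ is nef, discarding components does not raise the degree. In the end $G'$ occurs with multiplicity at least $\ell$. Thus $\ell\deg G'\le2^cL^\nu$.
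\end{proof}
\end{segment}

\begin{segment}\label{subgroups}
Let $G'\subset G$ be a connected algebraic subgroup of codimension $c>0$, and let $B\subset A\times A$ be its image. Let $B_1\subset A$ be the first projection of $B$, and define $B_2\subset A$ by $0\times B_2=(B\cap(0\times A))^0$. Let $a_i$ be the codimension of $B_i$ in $A$. Let $\Omega\subset H\oplus P$ be the annihilator of $\Lie G'$, and put
\[
s=\dim(\Omega\cap\Xi),\qquad r=c-s,\qquad \delta=\frac{na_1+(g+d)a_2}{g}-s .
\]

\begin{proclamation}{Lemma}
\textup{(a)} We have $L^\nu/\deg G'\ll X^{a_1}T^{c-a_1-a_2}$, uniformly in $G'$.

\textup{(b)} We have $\delta\ge0$. If $\delta=0$, then $r>0$.
\end{proclamation}

\begin{proof}
(a) The class of $L$ is $Xh_1+h_2+TZ_\infty$, where $h_i$ is the pullback of $L_0$ from the $i$-th factor. These three classes are nef. Put $v=\dim(G'\cap V)$. The closure of $G'$ is fibred over $B$ in linear spaces of dimension $v$. So its intersection number with $h_1^{g-a_1}h_2^{g-a_2}Z_\infty^v$ equals $h_1^{g-a_1}h_2^{g-a_2}\cdot B$, which is a positive integer. Hence $\deg G'\ge X^{g-a_1}T^v$. By \eqref{volume} we have $L^\nu\ll X^gT^{g+d}$. Finally $c=a_1+a_2+g+d-v$.

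(b) Let $H_B\subset H\oplus H$ be the kernel of restriction to $B$. We claim that
\begin{equation}\label{sandwich}
(C\oplus C)\cap H_B\ \subset\ \Omega\ \subset\ H_B .
\end{equation}
The first inclusion is clear. Since $G'$ is a vector extension of $B$, there is a homomorphism $E(B)\to G'$ over $B$. It differs from the composition $E(B)\to E(Y)\to G$ by a homomorphism to $V$, which is zero by \eqref{UVE}. This gives the second inclusion.

If $(\xi,\eta)\in H_B$, then $\eta\in H_{B_2}$. If moreover $\eta=0$, then $\xi\in H_{B_1}$. So the second projection maps $\Omega\cap\Xi$ into $P\cap H_{B_2}$, with kernel contained in $N\cap H_{B_1}$. By \eqref{semistable},
\[
s\le\dim(N\cap H_{B_1})+\dim(P\cap H_{B_2})\le\frac{na_1}{g}+\frac{(g+d)a_2}{g}.
\]
Thus $\delta\ge0$.

Suppose that $\delta=r=0$, so that $\Omega\subset\Xi$. Define $B_0$ by $B_0\times0=(B\cap(A\times0))^0$. The first projection of $(C\oplus C)\cap H_B$ is $C\cap H_{B_0}$. Since $\phi(C)=0$, it follows from \eqref{sandwich} that $C\cap H_{B_0}\subset N$. Then \eqref{semistable} gives $\codim B_0\le(n/g)\codim B_0$. As $n<g$, we get $B_0=A$.

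Therefore $B=A\times B_2$, $a_1=0$ and $\Omega\subset0\oplus(P\cap H_{B_2})$. Since $\dim\Omega=s=(g+d)a_2/g$, this inclusion is an equality, and equality holds in \eqref{semistable} for $P$ and $B_2$. Also $B_2\ne A$, because $c>0$. So the conjugates of $P\cap H_{B_2}$ span $P$. On the other hand $\Omega\subset\Xi$ says that $\phi$ maps $P\cap H_{B_2}$ into $N\cap N'=0$. As $\phi$ is defined over $K$, we obtain $\phi=0$, which we have excluded.
\end{proof}
\end{segment}

\begin{segment}\label{zero}
\begin{segproc}{Proposition}
For large $X$ there is a real number $w\ge W$ with $w\asymp W$ such that the power series of every nonzero $F\in\Sscr$ contains a monomial $x^\alpha y^\beta$ with
\[
|\alpha|+w|\beta|\le wm/2 .
\]
\end{segproc}

\begin{proof}
Let $\Lambda\ge1$ be a constant, to be chosen below. Put $T_i=\Lambda T$ for the coordinates $x$ and $T_i=m/(2\nu)$ for the coordinates $y$. Put $w=2\nu\Lambda T/m$. The inequality in the statement then reads $\|(\alpha,\beta)\|\le\nu$.

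If some $F\neq0$ contains no such monomial, \eqref{philippon} gives a subgroup $G'$. The derivatives with respect to the $x_i$ span the annihilator of $\Xi$. So their images in $\Lie G/\Lie G'$ span a space of dimension $r$, and we can choose $\Phi$ to consist of $r$ coordinates $x_i$ and $s$ coordinates $y_j$. With \eqref{subgroups}~(a) we get
\[
(\Lambda T)^r(T/W)^s\ll X^{a_1}T^{c-a_1-a_2},
\]
that is, $\Lambda^r(T/X)^{a_1}T^{a_2}\ll W^s$. By \eqref{numerics} this implies
\[
\Lambda^rW^\delta\le c_0,
\]
where $c_0\geq1$ is independent of $\Lambda$, $G'$, $\phi$ and $X$. By \eqref{subgroups}~(b), either $\delta\ge1/g$, or $\delta=0$ and $r\ge1$. Both cases are impossible if $\Lambda=2c_0$ and $W>c_0^{\,g}$.
\end{proof}
\end{segment}

\begin{segment}\label{determinant}
Give $x^\alpha y^\beta$ the weight $|\alpha|+w|\beta|$. Order the monomials by weight, breaking ties lexicographically. The \emph{leading term} of a nonzero series is its least term. Let $\Escr$ be the set of exponents of the leading terms of the nonzero elements of $\Sscr$. It has $\rho$ elements. By \eqref{zero}, every $\gamma=(\alpha,\beta)\in\Escr$ satisfies
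\begin{equation}\label{exponents}
|\beta|\le m/2,\qquad|\gamma|\ll T .
\end{equation}
Put
\[
\Delta=\det\bigl(\partial^\gamma F_i(0)/\gamma!\bigr)_{\gamma\in\Escr,\ 1\le i\le\rho}\ \in K .
\]
The space $\Sscr$ has a basis whose leading terms are the monomials with exponents in $\Escr$. For this basis the matrix of coefficients is unitriangular. So $\Delta$ is the determinant of the change of basis from it to $(F_i)$. In particular $\Delta\ne0$.

Let $(\tilde x,\tilde y)$ be other formal coordinates, over an extension of $K$. Suppose that all terms of $\tilde x_i-x_i$ have weight $>1$ and all terms of $\tilde y_j-y_j$ have weight $>w$. Then every series has the same leading exponent and leading coefficient in both systems. By the description just given, \emph{$\Delta$ is also the determinant of the coefficients of the monomials $\tilde x^\alpha\tilde y^\beta$, $(\alpha,\beta)\in\Escr$, in the series $F_i$}.
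\end{segment}


\section{Values of the mod $p$ period morphism}

\begin{segment}\label{graph}
Let $\pfr$ be a prime of $R$ with residue field $\FF_p$, where $p\le X$. In \eqref{graph}--\eqref{divisibility} we regard $Y$ and $G$ as schemes over the completion $\ZZ_p$ of $R$ at $\pfr$. Let $\Gamma_0\subset Y_{\FF_p}$ be the graph of $\pi$, and let $\Gamma\subset G_{\FF_p}$ be the graph of the homomorphism
\[
E(A)_{\FF_p}\xrightarrow{\ E(\pi)\ }E(A)_{\FF_p}\longrightarrow(E_P)_{\FF_p}.
\]
Let $I\subset\Oscr_Y$ and $J\subset\Bscr$ be the ideals of $\Gamma_0$ and $\Gamma$. Both contain $p$. The invariant differentials of $G_{\FF_p}$ that vanish on $\Gamma$ are the pairs $(-\pi^*\eta,\eta)$. Condition \eqref{condition} says exactly that they lie in the reduction of $\Xi$.
\end{segment}

\begin{segment}\label{length}
\begin{segproc}{Lemma}
Put $\Qscr=\Bscr_T/(\Bscr_T\cap J^m)$. Then the $\ZZ_p$-module $H^0(Y,\Qscr\otimes M)$ has length at most $\rho m/4$.
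\end{segproc}

\begin{proof}
Let $u=(u_1,\dots,u_g)$ and $u'=(u'_1,\dots,u'_d)$ be local fibre coordinates for the two factors of $G$. The homomorphism that defines $\Gamma$ is linear on the vector parts. Lift its matrix to a matrix $\mathsf a$ over $\ZZ_p$. Locally on $Y$, the ideal $J$ is then generated by $I$ and the entries of $v=u'-\mathsf au-h$, where $h$ is a vector of functions on $Y$. Hence locally
\[
J^m=\bigoplus_{\alpha,\beta}I^{m-|\beta|}\,u^\alpha v^\beta ,
\]
where $I^j=\Oscr_Y$ for $j\le0$. The leading forms $\bar u$ and $\bar v=\bar u'-\mathsf a\bar u$ are defined on all of $Y$. So for the filtration by degree we have, globally,
\[
\gr\Qscr\cong\bigoplus_{|\alpha|+|\beta|\le T,\ |\beta|<m}\Oscr_Y/I^{m-|\beta|}.
\]
There are at most $(T+1)^gm^d$ summands.

The conormal bundle of the subgroup $\Gamma_0$ in $Y_{\FF_p}$ is trivial of rank $g$. The bundle $I/I^2$ is an extension of it by the trivial line bundle generated by $p$. As $\Gamma_0$ is regularly embedded, $I^j/I^{j+1}$ is the $j$-th symmetric power of $I/I^2$. So for $j\le m$ the sheaf $\Oscr_Y/I^j$ is an iterated extension of at most $m^{g+1}$ copies of $\Oscr_{\Gamma_0}$.

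The restriction of $M$ to $\Gamma_0\cong A_{\FF_p}$ is $L_0^{\otimes X}\otimes\pi^*L_0=L_0^{\otimes(X+p)}$. Its space of sections has dimension $\chi(X+p)^g\le\chi(2X)^g$. The length in question is therefore at most
\[
\chi(2X)^g(T+1)^gm^{g+d+1}.
\]
By \eqref{numerics}, \eqref{rho} and the choice of $\varepsilon$, this is at most $\rho m/4$.
\end{proof}
\end{segment}

\begin{segment}\label{coordinates}
The coordinates $(x,y)$ are in general not $p$-integral, and the exponents in $\Escr$ may exceed $p$. We therefore replace them. Let $\hat\Oscr=\ZZ_p[\![t_1,\dots,t_\nu]\!]$ be the completion of $G$ along the zero section, and put $\mfr=(t_1,\dots,t_\nu)$.

\begin{proclamation}{Lemma}
Let $\pfr\in\Sigma(\phi,X)$. There are coordinates $(\tilde x,\tilde y)$ of $\hat\Oscr$ over $\ZZ_p$ which agree with $(x,y)$ up to terms of degree at least $p$, and which satisfy $J\hat\Oscr\subset(p,\tilde y)$.
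\end{proclamation}

\begin{proof}
Let $\omega=\sum f_i\,dt_i$ be an invariant differential over $\ZZ_p$. The part of degree $k$ of its primitive is $1/k$ times the part of degree $k$ of $\sum t_if_i$. So the sum $l_\omega$ of the parts of degree less than $p$ lies in $\hat\Oscr$, and $dl_\omega\equiv\omega$ modulo $\mfr^{p-1}$.

Suppose that the reduction of $\omega$ vanishes on $\Gamma$. The restriction of $l_\omega$ to $\Gamma$ is a power series over $\FF_p$ without constant term, and its differential vanishes to order $p-1$. So it vanishes to order $p$. This means that $l_\omega\in J\hat\Oscr+\mfr^p$.

Consider the lattice spanned over $\ZZ_p$ by our basis of $\Xi$. By \eqref{graph} it has a basis $(\omega_j)$ whose first $g+d$ members reduce to a basis of the invariant differentials vanishing on $\Gamma$. For $j\le g+d$ choose $y'_j\in J\hat\Oscr$ congruent to $l_{\omega_j}$ modulo $\mfr^p$. For $j>g+d$ put $y'_j=l_{\omega_j}$. Since $\Gamma$ is smooth of codimension $g+d$ in the special fibre, we have $J\hat\Oscr=(p,y'_1,\dots,y'_{g+d})$.

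An invertible matrix over $\ZZ_p$ carries $(\omega_j)$ to $(dy_j)$. Apply it to $y'$ to obtain $\tilde y$, and put $\tilde x_i=l_{dx_i}$. These series are coordinates, because their differentials at the origin form an integral basis.
\end{proof}
\end{segment}

\begin{segment}\label{divisibility}
\begin{segproc}{Proposition}
If $\pfr\in\Sigma(\phi,X)$ has norm $p>w$, then $\mathrm{ord}_\pfr(\Delta)\ge\rho m/4$.
\end{segproc}

\begin{proof}
A monomial of degree at least $p$ has weight greater than $w$. By \eqref{determinant} we may thus compute $\Delta$ in the coordinates of \eqref{coordinates}.

Let $\Sscr_p$ be the $\ZZ_p$-lattice with basis $F_1,\dots,F_\rho$, and let $\Sscr'_p$ be the kernel of $\Sscr_p\to H^0(Y,\Qscr\otimes M)$. By \eqref{length} the quotient $\Sscr_p/\Sscr'_p$ has length $\ell\le\rho m/4$. The determinant $\Delta'$ formed with a basis of $\Sscr'_p$ in place of $(F_i)$ has valuation $\mathrm{ord}_\pfr(\Delta)+\ell$.

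The series of any element of $\Sscr'_p$ lies in $(p,\tilde y)^m$. For $(\alpha,\beta)\in\Escr$, its coefficient of $\tilde x^\alpha\tilde y^\beta$ therefore has valuation at least $m-|\beta|$, which is at least $m/2$ by \eqref{exponents}. So $\Delta'$ has valuation at least $\rho m/2$, and the proposition follows.
\end{proof}
\end{segment}

\begin{segment}\label{main}
\begin{segproc}{Theorem}
Let $A$ be any abelian variety over $K$, and let $U$, $N$ and $\Sigma(\phi,X)$ be as in \eqref{setup}. There is a constant $c$ such that for all $\phi$ and all $X\ge2$
\[
\#\Sigma(\phi,X)\ \le\ c\,X^{g/(g+d-n)}\Bigl(1+\frac{\log\|\phi\|}{\log X}\Bigr).
\]
\end{segproc}

\begin{proof}
By \eqref{setup} and \eqref{reduction} we may assume that $A$ is simple over $K$ and that $\phi\ne0$. We may also assume that $X$ is a large integer.

By \eqref{exponents}, Lemma \eqref{size} applies to all $\gamma\in\Escr$. Multiply $\Delta$ by $\prod_{\gamma\in\Escr}\gamma!$ and by the $\rho$-th power of the denominator in that lemma. The result is a nonzero algebraic integer $\Delta_1$. Expanding the determinant and using $\log\rho!\ll\rho\log X$, we get
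\[
\log|\mathrm N_{K/\QQ}(\Delta_1)|\ll\rho\,T\log(X\|\phi\|).
\]
Each $\pfr\in\Sigma(\phi,X)$ of norm $p>w$ contributes at least $\frac14\rho m\log p$ to the left side, by \eqref{divisibility}. Since $\log w\gg\log X$ and $T/m\ll W$, the number of these primes is $O\bigl(W\log(X\|\phi\|)/\log X\bigr)$. The number of primes of norm at most $w$ is $O(W)$. Finally $W\asymp X^{g/(g+d-n)}$.
\end{proof}
\end{segment}

\begin{segment}\label{transcendence}
Let $\Sigma$ be a set of rational primes of positive upper density. We define algebraic and transcendental sequences indexed by $\Sigma$ as in the introduction.

\begin{proclamation}{Corollary}
Let $K=\QQ$, and choose bases of $H/C$ and $H$. The matrix $(\varphi_p)_{p\in\Sigma}$ has $g$ transcendental entries, no two of which lie in the same row or column.
\end{proclamation}

\begin{proof}
Suppose not. By Hall's marriage theorem there are $d$ columns whose transcendental entries all lie in a set of $n<d$ rows. Let $U$ and $N$ be spanned by the corresponding basis vectors. All entries of the block $U\to H/N$ are algebraic. So for almost all $p\in\Sigma$ they are roots of one squarefree polynomial $f\in\ZZ[t]$.

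After inverting an integer, the scheme of matrices whose entries are roots of $f$ is finite and \'etale. It is thus a disjoint union of spectra of localized rings of integers of number fields $K_1,\dots,K_k$. Each $K_i$ carries a tautological matrix $\phi_i$. For almost all $p\in\Sigma$ the block is an $\FF_p$-point of this scheme. This point is a prime of degree one of some $K_i$ at which the block is the reduction of $\phi_i$. By \eqref{main}, applied over the fields $K_i$, the set $\Sigma$ has only $O(X^{g/(g+1)})$ elements up to $X$. This is a contradiction.
\end{proof}
\end{segment}

\begin{segment}
The uniformity in $\phi$ shows that a block is rarely congruent to any matrix of small height.

\begin{proclamation}{Corollary}
Let $K=\Q\relax Q$, and let $0<\theta<(d-n)/\bigl((g+d-n)(d(2g-n)+1)\bigr)$. For all $p$ outside a set of density zero, the block $U\to H/N$ of $\varphi_p$ is not the reduction of any $\phi$ with $\|\phi\|\le p^\theta$.
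\end{proclamation}

\begin{proof}
There are $O(X^{\theta(d(2g-n)+1)})$ matrices of size at most $X^\theta$. Sum the bound \eqref{main} over them.
\end{proof}
\end{segment}

\begin{segment}
The theorem also bounds from below the affine span of the periods along any set of primes that is not too thin.

\begin{proclamation}{Corollary}
Let $\phi_0+\Mscr$ be an affine $K$-subspace of $\Hom(H/C,H)$. Suppose that the number of primes of degree one and of norm at most $X$ at which $\varphi_\pfr$ lies in its reduction is not $O(X^{g/(g+1)})$. Then for every subspace $U\subset H/C$ the space $\sum_{\psi\in\Mscr}\psi(U)$ has dimension at least $\dim U$.
\end{proclamation}

\begin{proof}
Otherwise apply \eqref{main} with this space as $N$.
\end{proof}
\end{segment}

\begin{segment}\label{sharp}
We show that the theorem is sharp in two respects. Let $E$ be an elliptic curve with complex multiplication defined over $K$, and let $A=E^g$. The complex multiplication splits the Hodge filtration of $E$, so it gives a section $\sigma\colon H/C\to H$. Frobenius commutes with the endomorphisms of $E$. Hence at almost all primes of degree one
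\[
\varphi_\pfr=a_\pfr\,\sigma ,
\]
where $a_\pfr\in\ZZ$ is the trace of Frobenius of $E$.

Let $U$ be the subspace coming from the first $d$ factors, and let $N=\sigma(U)$. Then $n=d$, and the block is zero at almost all primes of degree one. So the hypothesis $d>n$ is needed for every $d\le g$.

Now take $d=g$ and $n=0$. Since $|a_\pfr|\le2\sqrt X$, some integer $a$ with $|a|\le2\sqrt X$ satisfies $\#\Sigma(a\sigma,X)\gg\sqrt X/\log X$. The bound in \eqref{main} is $O(\sqrt X)$ in this case.
\end{segment}

\begin{segment}
Finally we make one case explicit. Let $f\in\ZZ[x]$ be squarefree of degree $2g+1$, and write $f^{(p-1)/2}=\sum_kc_kx^k$. The classes $x^{j-1}dx/y$ with $1\le j\le2g$ form a basis of the first de Rham cohomology of the smooth projective curve with affine equation $y^2=f(x)$. For large $p$ the Cartier operator sends the $j$-th class to $\sum_{i=1}^gc_{ip-j}\,x^{i-1}dx/y$. It is the transpose of $\varphi_p$ for the cup product. So for each $1\le i\le g$ and each $(b_1,\dots,b_{2g})\in\QQ^{2g}$, the congruences
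\[
c_{ip-1}\equiv b_1,\quad\dots,\quad c_{ip-2g}\equiv b_{2g}\pmod p
\]
hold simultaneously for only $O(X^{g/(g+1)})$ primes $p\le X$.
\end{segment}


\begin{thebibliography}{CDSS}
\bibitem[BBM]{BBM} P.~Berthelot, L.~Breen, W.~Messing: {\it Th\'eorie de Dieudonn\'e cristalline II}, Lecture Notes in Mathematics {\bf 930}, Springer, 1982.
\bibitem[Bm]{Bm} E.~Bombieri: {\it Counting points on curves over finite fields (d'apr\`es S.~A.~Stepanov)}, S\'eminaire Bourbaki, Exp.~430 (1972/73).
\bibitem[Bo]{Bo} J.-B.~Bost: {\it Algebraic leaves of algebraic foliations over number fields}, Publ.\ Math.\ IHES {\bf 93} (2001), 161--221.
\bibitem[CDSS]{CDSS} A.~C.~Cojocaru, R.~Davis, A.~Silverberg, K.~E.~Stange: {\it Arithmetic properties of the Frobenius traces defined by a rational abelian variety}, Int.\ Math.\ Res.\ Not.\ (2017).
\bibitem[El]{El} N.~Elkies: {\it Distribution of supersingular primes}, Ast\'erisque {\bf 198--200} (1991), 127--132.
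\bibitem[HB]{HB} D.~R.~Heath-Brown: {\it The density of rational points on curves and surfaces}, Ann.\ of Math.\ {\bf 155} (2002).
\bibitem[La]{La} S.~Lang: {\it Introduction to transcendental numbers}, Addison-Wesley, 1966.
\bibitem[Lt]{Lt} M.~Laurent: {\it Sur quelques r\'esultats r\'ecents de transcendance}, Ast\'erisque {\bf 198--200} (1991), 209--230.
\bibitem[LZ]{LZ} F.~Luca, W.~Zudilin: {\it Poor man's transcendence for Frobenius traces of elliptic curves}, preprint 2025.
\bibitem[MM]{MM} B.~Mazur, W.~Messing: {\it Universal extensions and one dimensional crystalline cohomology}, Lecture Notes in Mathematics {\bf 370}, Springer, 1974.
\bibitem[Mo]{Mo} S.~Mochizuki: {\it A survey of the Hodge--Arakelov theory of elliptic curves I}, Proc.\ Sympos.\ Pure Math.\ {\bf 70} (2002).
\bibitem[MS]{MS} T.~Matsusaka, S.~Seki: {\it Some results on naive transcendence in the ring of integers modulo infinitely large primes}, arXiv:2604.25566.
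\bibitem[MW]{MW} B.~Moonen, T.~Wedhorn: {\it Discrete invariants of varieties in positive characteristic}, Int.\ Math.\ Res.\ Not.\ (2004), 3855--3903.
\bibitem[Ph1]{Ph1} P.~Philippon: {\it Lemmes de z\'eros dans les groupes alg\'ebriques commutatifs}, Bull.\ Soc.\ Math.\ France {\bf 114} (1986), 355--383.
\bibitem[Ph2]{Ph2} P.~Philippon: {\it Nouveaux lemmes de z\'eros dans les groupes alg\'ebriques commutatifs}, Rocky Mountain J.\ Math.\ {\bf 26} (1996), 1069--1088.
\bibitem[Ro]{Ro} J.~Rosen: {\it Sequential periods of the crystalline Frobenius}, arXiv:1805.01885.
\bibitem[Sa]{Sa} P.~Salberger: {\it On the density of rational and integral points on algebraic varieties}, J.\ reine angew.\ Math.\ {\bf 606} (2007), 123--147.
\bibitem[Se]{Se} J.-P.~Serre: {\it Quelques applications du th\'eor\`eme de densit\'e de Chebotarev}, Publ.\ Math.\ IHES {\bf 54} (1981).
\bibitem[Ts]{Ts} Y.~Tsuruta: {\it On the finite transcendence of Frobenius traces for abelian varieties over $\QQ$}, arXiv:2605.17674.
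\bibitem[TZ]{TZ} J.~Thorner, A.~Zaman: {\it A Chebotarev variant of the Brun--Titchmarsh theorem and bounds for the Lang--Trotter conjectures}, Int.\ Math.\ Res.\ Not.\ (2018).
\bibitem[We]{We} T.~Wedhorn: {\it Flatness of the mod $p$ period morphism for the moduli space of principally polarized abelian varieties}, arXiv preprint, July 2005.
\bibitem[Zh]{Zh} C.~Zhang: {\it Ekedahl--Oort strata for good reductions of Shimura varieties of Hodge type}, Canad.\ J.\ Math.\ {\bf 70} (2018), 451--480.
\end{thebibliography}
\end{document}
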